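\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathop{\mathbf{E}}}
\newcommand{\Prb}{\mathop{\mathbf{Pr}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\gw}{\gamma_{\mathrm{w}}}
\newcommand{\I}{\mathcal{I}}

\title{Set Multi-Cover is as Easy to Round as Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the set multi-cover problem, every point has an integer demand and must be covered by that many distinct sets. Improved approximations for geometric set cover have so far been carried over to multi-cover by adapting their proofs, and the best general reduction loses a factor logarithmic in the demands. We show that only a constant factor is lost, in every set system. If the set cover LP has integrality gap at most $\gamma$ on all sub-instances, then multi-cover with arbitrary demands has a randomized $O(\gamma)$ approximation. This holds both with and without costs. Without costs we prove more. If there are $\eps$-nets of size $\alpha/\eps$, then any fractional solution can be rounded so that its size grows by a factor $1+O(\alpha/\lambda)$ and no point loses more than $\lambda$ units of coverage. The algorithms use no geometry, and need no procedure for finding nets.
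\end{abstract}

\section{Introduction}

An instance of \emph{set cover} consists of a finite set $P$ of points and a family $\mathcal F$ of subsets of $P$. It asks for the fewest sets of $\mathcal F$ whose union is $P$. In \emph{set multi-cover}, each point $p$ also carries an integer demand, and has to lie in at least that many chosen sets. Unless we say otherwise, a set may be chosen only once. In the weighted versions the sets have non-negative costs, and the total cost is minimized. On arbitrary set systems, the best approximation ratio for all these problems is logarithmic in $|P|$.

Geometric set systems admit much better ratios, and for set cover there is a single explanation. By the work of Clarkson \cite{Cla93}, Br\"onnimann and Goodrich \cite{BG95}, Long \cite{Lon01} and Even, Rawitz and Shahar \cite{ERS05}, $\eps$-nets of size $\alpha/\eps$ for the dual set system bound the integrality gap of the natural LP by $\alpha$. Thus every theorem on nets, however it is proved, is a theorem on set cover.

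No such principle has been available for multi-cover. Chekuri, Clarkson and Har-Peled \cite{CCH12} pointed out that a net for the LP solution does not meet the demands. They matched the known set cover ratios in two cases, by two different methods: splitting constraints when the VC dimension is bounded, and shallow cuttings when the union complexity is low. Bansal and Pruhs \cite{BP16} adapted the quasi-uniform sampling of Varadarajan \cite{Var10} and Chan et al.\ \cite{CGKS12}, and so handled weighted multi-cover in systems of low shallow-cell complexity. Kirkpatrick \cite{Kir15} built special ``multinets'' for art galleries. Raman and Ray \cite{RR22} used local search to get ratio $2+\eps$ for non-piercing regions.

Each of these results uses more about the set system than the size of its nets, and the extra hypotheses are real restrictions. For instance, vertex cover has integrality gap at most $2$, although its shallow-cell complexity is quadratic. The best general reduction that we know of is due to Bansal and Pruhs \cite{BP14}. It treats the demands one scale at a time, and loses a factor $O(\log d_{\max})$, where $d_{\max}$ is the largest demand. The loss can be capped at $O(\log\log|P|)$.

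\paragraph{Our results.}
We remove this loss. Below, $f$ is the optimum of the multi-cover LP. The \emph{hereditary gap} $\gamma$ of a set system is the largest integrality gap of an unweighted set cover instance obtained from it by deleting points and sets. The \emph{weighted hereditary gap} $\gw$ is defined in the same way, with arbitrary costs allowed. We write $\alpha(s)\le\gamma$ for the least $\alpha$ such that all restrictions of the dual system have $\eps$-nets of size $\alpha/\eps$ for all $\eps\ge1/s$.
\begin{itemize}
\item Multi-cover with arbitrary demands has an $O(\alpha(6f))$ approximation, and hence an $O(\gamma)$ approximation (Corollary~\ref{cor:multi}).
\item Weighted multi-cover with arbitrary demands has an $O(\gw)$ approximation (Theorem~\ref{thm:weighted}).
\item For every $\lambda>0$, any fractional solution can be rounded with additive shortfall less than $\lambda$ at every point, while its size grows by a factor $1+O(\gamma/\lambda)$ (Theorem~\ref{thm:round}). If sets may be repeated and all demands are at least $d$, this gives ratio $1+O(\sqrt{\gamma/d}+\gamma/d)$.
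\end{itemize}
All ratios are relative to the LP. Set cover is a special case of multi-cover, so the first two results determine the worst multi-cover gap over the sub-instances of \emph{every} set system, up to an absolute constant. Combined with the known bounds for set cover, they imply the approximation ratios of \cite{CCH12} and \cite{BP16}. They also apply where the hypotheses of those papers fail. Section~\ref{sec:apps} gives examples, and an extension to covering programs with arbitrary coefficients.

Both algorithms sample from the LP solution and then repair what is missing, as in \cite{CV07,AES10,CCH12}. What is new is the analysis of the repair. Without costs, it rests on the VC dimension of \emph{unions} of constraints. With costs, it rests on a stability argument for dual solutions. The closest precedent for the latter is a recent note of P\'alv\"olgyi \cite{Pal26}, which bounds the weighted set cover gap of hereditarily $2$-colorable systems by double sampling against dual solutions. That note does not treat demands.

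\section{Preliminaries}

\subsection{Problem statement and notation}

We work in the dual set system throughout. Thus $H=(V,E)$ has one \emph{element} $v\in V$ for each set of $\mathcal F$. It has one \emph{range} $e\in E$ for each point, consisting of the sets that contain this point. The ranges are listed explicitly. An instance $\I$ assigns to each range an integer demand $0\le d(e)\le|e|$, and to each element a cost $c_v\ge0$. A \emph{multi-cover} is a set $X\subseteq V$ with $|X\cap e|\ge d(e)$ for all $e\in E$.

For $x\in\R^V$ and $S\subseteq V$, we write $x(S)=\sum_{v\in S}x_v$. For $R\subseteq V$, the \emph{residual instance} $\I\setminus R$ has elements $V\setminus R$ and demands $\max\{0,d(e)-|R\cap e|\}$.

\subsection{LP relaxation, gaps and nets}

The LP relaxation of $\I$ is
\[
 f(\I)=\min\bigl\{\,c\cdot x \;:\; x\in[0,1]^V,\ x(e)\ge d(e)\text{ for all }e\in E\,\bigr\}.
\]
If $R\subseteq R'$ then $f(\I\setminus R')\le f(\I\setminus R)$. Indeed, dropping the coordinates in $R'\setminus R$ from a feasible solution leaves a feasible solution.

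\begin{defn}\label{def:gap}
The \emph{weighted hereditary gap} $\gw$ is the least number $g\ge1$ with the following property. For all $c,z\in\R_{\ge0}^V$, there is a set $N\subseteq\supp z$ with $c(N)\le g\,(c\cdot z)$ that meets every range $e$ with $z(e)\ge1$. The \emph{hereditary gap} $\gamma$ is defined in the same way, with $c\equiv1$.
\end{defn}

This agrees with the description in the introduction, because $z$ is a fractional cover of the sub-instance with elements $\supp z$ and ranges $\{e:z(e)\ge1\}$.

\begin{defn}\label{def:alpha}
Let $\alpha(s)$ be the least number $\alpha\ge1$ with the following property. For every non-empty $W\subseteq V$ and every real $k$ with $1\le k\le s$, there is a set $N\subseteq W$ with $|N|\le\alpha k$ that meets every range $e$ with $|e\cap W|\ge|W|/k$. Such an $N$ is a \emph{$(1/k)$-net} of $W$.
\end{defn}

Taking $z=k/|W|$ on $W$ shows that $\alpha(s)\le\gamma$. Taking $N=\{v:z_v\ge1/|V|\}$ shows that $\gamma\le\gw\le|V|$. None of these parameters grows when elements or ranges are deleted.

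Deletion of elements has to be allowed in the definitions. Adding one element to all the ranges makes set cover trivial, while multi-cover with demand $2$ becomes the original set cover problem.

\subsection{Two facts from probability}

A family $\mathcal U$ of subsets of $V$ \emph{shatters} $S\subseteq V$ if every subset of $S$ equals $S\cap U$ for some $U\in\mathcal U$. Its \emph{VC dimension} is the largest size of a shattered set. We use the following standard results.
\begin{itemize}
\item[(F1)] There is an absolute constant $C_0\ge1$ such that the following holds. If $\mathcal U$ has VC dimension at most $D$, where $D\ge1$, and the $\sigma_v$ are independent uniform signs, then for every $S\subseteq V$,
\[
 \Ex\Bigl[\max_{U\in\mathcal U}\Bigl|\sum_{v\in S\cap U}\sigma_v\Bigr|\Bigr]\le C_0\sqrt{D|S|}.
\]
This is Dudley's chaining bound; see \cite[Section 8.3]{Ver18}.
\item[(F2)] A sum of independent $0/1$ variables with mean $\mu$ is at most $\lceil\mu\rceil$ with probability at least $1/2$ \cite{JS68}.
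\end{itemize}

\section{Multi-cover in spaces with small nets}\label{sec:unweighted}

This section is devoted to the following rounding theorem. All costs here are $1$.

\begin{theorem}\label{thm:round}
There is an absolute constant $C$ such that the following holds. Given a set system $(V,E)$, a vector $x\in[0,1]^V$, a number $\lambda>0$ and a number $\alpha\ge\alpha(6x(V)/\lambda)$, one can compute in expected polynomial time a set $X\subseteq\supp x$ with
\[
 |X|\le\Bigl(1+\frac{C\alpha}{\lambda}\Bigr)x(V)
 \qquad\text{and}\qquad
 |X\cap e|>x(e)-\lambda\quad\text{for all }e\in E.
\]
\end{theorem}

Apply this with $\lambda=1$ to an optimal solution of the LP. Since the demands are integers, $X$ is a multi-cover, and we obtain the following.

\begin{corollary}\label{cor:multi}
For every unweighted multi-cover instance with LP value $f$, one can compute in randomized polynomial time a multi-cover of size $O(\alpha(6f)\,f)=O(\gamma f)$.
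\end{corollary}

\paragraph{Intuition.}
Sample the elements at a rate somewhat above $x$. Some ranges receive too few elements. Collect such ranges greedily into a set $U$, judging each range only by its part outside the current $U$. When the process stops, the sample serves every range well outside $U$, so it remains to round $x$ on $U$. The shortfalls of the collected parts add up. Hence, if $U$ is large, then the sample is very inaccurate on one union of few ranges. Small nets force such unions to have small VC dimension, which rules this out. The demands never enter the argument, so nothing is paid for their number of scales.

\subsection{Unions of ranges}

Let $E^{m}$ be the family of all unions of at most $m$ ranges, including the empty set. The next lemma is the contrapositive of an argument used for lower bounds on nets \cite{PT13,KMP16}. See \cite{CKM18} for the use of those constructions to bound the VC dimension of unions from below.

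\begin{lemma}\label{lem:vc}
If $\alpha\ge\alpha(2m)$, then $E^m$ has VC dimension at most $4\alpha m$.
\end{lemma}

\begin{proof}
Let $S\ne\emptyset$ be shattered, and let $N\subseteq S$ be a $(1/2m)$-net of $S$ with $|N|\le2\alpha m$. Then $S\setminus N=S\cap U$ for some union $U$ of at most $m$ ranges. None of these ranges meets $N$, so each has fewer than $|S|/(2m)$ elements of $S$. Thus $|S\setminus N|\le|S|/2$, and $|S|\le2|N|\le4\alpha m$.
\end{proof}

Fix an integer $K\ge256C_0^2$.

\begin{lemma}\label{lem:dev}
Let $\alpha\ge\alpha(2m)$, and let $T$ contain each $v\in V$ independently with probability $p_v$. With probability at least $3/4$,
\[
 \Delta:=\max_{U\in E^m}\bigl(p(U)-|T\cap U|\bigr)\le\sqrt{K\alpha m\,p(V)}.
\]
\end{lemma}

\begin{proof}
By symmetrization, (F1), Lemma~\ref{lem:vc} and Jensen's inequality,
\[
 \Ex[\Delta]\le2\Ex\Bigl[\max_{U\in E^m}\Bigl|\sum_{v\in T\cap U}\sigma_v\Bigr|\Bigr]
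 \le2C_0\Ex\Bigl[\sqrt{4\alpha m|T|}\Bigr]\le4C_0\sqrt{\alpha m\,p(V)}.
\]
We have $\Delta\ge0$, since $\emptyset\in E^m$. The claim follows from Markov's inequality.
\end{proof}

\subsection{One round of sampling}

\begin{lemma}\label{lem:round}
Let $x\in[0,1]^V$ satisfy $f:=x(V)>\lambda>0$. Let $\alpha\ge\alpha(3f/\lambda)$ and $\eta=8K\alpha/\lambda$. In expected polynomial time one can compute a set $Y\subseteq\supp x$, and a vector $x'$ with $0\le x'\le x$ that vanishes on $Y$, such that
\begin{itemize}
\item[(i)] $|Y\cap e|+x'(e)\ge x(e)-\lambda$ for all $e\in E$;
\item[(ii)] $x'(V)\le f/4$;
\item[(iii)] $|Y|+x'(V)\le(1+2\eta)f$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B=\{v:(1+\eta)x_v\ge1\}$. Let $z$ equal $x$ outside $B$, and $0$ on $B$. Let $T$ contain each $v$ independently with probability $p_v=(1+\eta)z_v$. Define the \emph{deficit} of a set $S\subseteq V$ by
\[
 \df(S)=z(S)-|T\cap S|.
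\]
It is additive over disjoint sets.

Start with $U=\emptyset$. As long as some range $e$ has $\df(e\setminus U)>\lambda$, replace $U$ by $U\cup e$. This takes at most $|V|$ steps. At the end, put $Y=B\cup(T\setminus U)$, and let $x'$ equal $z$ on $U$ and $0$ elsewhere. Then $x'$ vanishes on $Y$. By the stopping rule,
\[
 |Y\cap e|+x'(e)=|B\cap e|+|T\cap(e\setminus U)|+z(e\cap U)
 \ge x(B\cap e)+z(e\setminus U)-\lambda+z(e\cap U),
\]
and the right side equals $x(e)-\lambda$. So (i) always holds.

We show that (ii) and (iii) hold with probability at least $1/4$. This suffices, since we can test them and resample. Put
\[
 h=\frac{K\alpha f}{(1+\eta)\lambda^2}\qquad\text{and}\qquad m=\lfloor h\rfloor+1.
\]
Then $h\le f/(8\lambda)$, so $2m\le3f/\lambda$ and Lemma~\ref{lem:dev} applies. By that lemma and (F2), with probability at least $1/4$ we have both
\begin{equation}\label{eq:good}
 \Delta\le\sqrt{K\alpha m(1+\eta)f}=(1+\eta)\lambda\sqrt{hm}
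 \qquad\text{and}\qquad |T|\le p(V)+1.
\end{equation}
Assume from now on that \eqref{eq:good} holds.

After $j\ge1$ steps we have $U\in E^j$ and $z(U)\ge\df(U)>j\lambda$. Therefore
\begin{equation}\label{eq:drift}
 p(U)-|T\cap U|=\df(U)+\eta z(U)>(1+\eta)\lambda j.
\end{equation}
For $j=m$ this contradicts \eqref{eq:good}, because $h<m$. So the process makes at most $m-1\le h$ steps. We claim that the final set $U$ satisfies
\begin{equation}\label{eq:small}
 \df(U)+\eta z(U)\le\eta f/4.
\end{equation}
This is trivial if no step is made. Otherwise $h\ge1$, so $m\le2h$. The left side of \eqref{eq:small} is then at most
\[
 \Delta\le2(1+\eta)\lambda h=2K\alpha f/\lambda=\eta f/4,
\]
as claimed.

Since $\df(U)\ge0$, inequality \eqref{eq:small} gives $x'(V)=z(U)\le f/4$, which is (ii). Finally,
\[
 |Y|+x'(V)=|B|+|T|+\df(U)\le(1+\eta)x(B)+(1+\eta)z(V)+1+\eta f/4.
\]
The right side is at most $(1+2\eta)f$, because $\eta f\ge8K\alpha\ge8$. This is (iii).
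\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Put $x^0=x$, $f=x(V)$ and $\lambda_j=\lambda/2^{j+1}$. In round $j=0,1,\dots$, let $f_j=x^j(V)$, and stop if $f_j\le\lambda_j$. Otherwise apply Lemma~\ref{lem:round} to $x^j$ and $\lambda_j$, obtaining a set $Y_j$ and a vector $x^{j+1}$.

By (ii) we have $f_j\le f/4^j$. Hence $3f_j/\lambda_j\le6f/\lambda$, so the same $\alpha$ is valid in every round. Also, the process stops in some round $J=O(\log(2+f/\lambda))$. The sets $Y_j$ are disjoint, because the supports of the $x^j$ decrease and $x^{j+1}$ vanishes on $Y_j$. We output $X=\bigcup_{j<J}Y_j$.

Summing (i) over the rounds gives
\[
 |X\cap e|\ge x(e)-\sum_{j<J}\lambda_j-x^J(e)\ge x(e)-\sum_{j\le J}\lambda_j>x(e)-\lambda.
\]
Summing (iii) gives
\[
 |X|\le f+\sum_{j<J}\frac{16K\alpha}{\lambda_j}\cdot\frac{f}{4^j}\le f+\frac{64K\alpha}{\lambda}f.
\]
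So we may take $C=64K$.
\end{proof}

\begin{remark}
The algorithm need not be told $\alpha$. Property (i) holds for any guess, and (ii) and (iii) can be tested. So one can try every power of two up to $2|V|$, abandon a guess after polynomially many failed samples, and keep the smallest output.
\end{remark}

\begin{remark}
For $\lambda\le\alpha$ the trade-off is optimal up to the constant $C$. Let $\alpha$ be an integer, and let the ranges be all $\alpha$-subsets of a large set $V$, so that $\gamma\le\alpha$. For $x\equiv\lambda/\alpha$, the set $X$ must meet every range. Hence $|X|>|V|-\alpha=(1-o(1))(\alpha/\lambda)\,x(V)$.
\end{remark}

\section{Multi-cover with costs}\label{sec:weighted}

A set $U$ of small fractional size can carry most of the cost, so the preceding proof does not handle costs. We now construct, for the analysis only, a set $U$ that contains \emph{each} element with small probability. We first do so for the ranges that the sample misses completely. A majority vote then extends the construction to all demands at once.

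Throughout this section, $g$ is any number with $g\ge\gw$. For $y\in\R_{\ge0}^E$ we write $|y|=\sum_ey_e$, and we call $\ell_y(v)=\sum_{e\ni v}y_e$ the \emph{load} of $v$. We say that $y$ \emph{avoids} a set $N$ if $y_e=0$ for every range $e$ that meets $N$.

\subsection{Dual solutions that avoid a random half}

Let $Z$ be a finite multiset of elements with positive costs. We treat its copies as distinct, and each copy inherits the cost and the ranges of its original. Let $\psi(a)=a/(1+a)$. Fix $\theta\in(0,1)$, and put $b=2g/\theta^4$. For $N\subseteq Z$, define
\[
 G_Z(N)=\max_{y\text{ avoids }N}\Bigl(\sum_{v\in Z}c_v\,\psi\bigl(\ell_y(v)/c_v\bigr)-b|y|\Bigr).
\]
The maximum is attained, since the sum is bounded and $b>0$. The function $G_Z$ is non-increasing, and $0\le G_Z\le c(Z)$.

\begin{lemma}\label{lem:half}
If $T$ is a uniformly random subset of $Z$, then $\Ex[G_Z(T)]\le5\theta\,c(Z)$.
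\end{lemma}

The proof combines stability of a regularized optimum, as in \cite{BE02}, with a leave-one-out count, as in \cite{GW01}.

\begin{proof}
Write $G=G_Z$. For each $N\subseteq Z$ fix a maximizer $y^N$, and put $\phi^N_v=\psi(\ell_{y^N}(v)/c_v)\in[0,1]$.

\emph{Step 1: stability.} For $a,a'\ge0$, a direct computation gives
\[
 \psi\Bigl(\frac{a+a'}2\Bigr)-\frac{\psi(a)+\psi(a')}2
 =\frac{(1+a)(1+a')}{2(2+a+a')}\bigl(\psi(a)-\psi(a')\bigr)^2
 \ge\frac14\bigl(\psi(a)-\psi(a')\bigr)^2 .
\]
If $N\subseteq M$, then $(y^N+y^M)/2$ avoids $N$, so its objective value is at most $G(N)$. Hence
\begin{equation}\label{eq:stable}
 \sum_{v\in Z}c_v\bigl(\phi^N_v-\phi^M_v\bigr)^2\le2\bigl(G(N)-G(M)\bigr).
\end{equation}

\emph{Step 2: a cheap subset of $T$.} Let $A=A(T)$ minimize $c(N)/\theta+G(N)$ over all $N\subseteq T$. Ties are broken by a fixed total order on the subsets of $Z$. Comparing with $N=\emptyset$ gives
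\begin{equation}\label{eq:cheap}
 c(A)\le\theta\,c(Z).
\end{equation}

\emph{Step 3: $\phi^A$ is small on $T$.} Put $s=2g/\theta^3$. Apply Definition~\ref{def:gap} with $z_v$ equal to the number of copies of $v$ in $T$, divided by $s$. This yields $N\subseteq T$ with $c(N)\le g\,c(T)/s\le\theta^3c(Z)/2$ that meets every range having at least $s$ copies in $T$. Let $M=A\cup N$. By the choice of $A$,
\[
 G(A)-G(M)\le c(N)/\theta\le\theta^2c(Z)/2.
\]
So \eqref{eq:stable} and the Cauchy--Schwarz inequality give $\sum_{v\in Z}c_v|\phi^A_v-\phi^M_v|\le\theta\,c(Z)$.

Since $y^M$ avoids $N$, every range in its support has fewer than $s$ copies in $T$. Moreover, $b|y^M|\le c(Z)$, because $G(M)\ge0$. Using $\psi(a)\le a$, we get
\[
 \sum_{v\in T}c_v\phi^M_v\le\sum_{v\in T}\ell_{y^M}(v)\le s\,|y^M|\le\frac sb\,c(Z)=\theta\,c(Z).
\]
Therefore, for every $T$,
\begin{equation}\label{eq:inside}
 \sum_{v\in T}c_v\phi^A_v\le2\theta\,c(Z).
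\end{equation}

\emph{Step 4: $\phi^A$ is small outside $T$.} Fix $v\in Z$, and put $T^-=T\setminus\{v\}$ and $T^+=T\cup\{v\}$. If $v\notin A(T^+)$, then $A(T^+)=A(T^-)$. So in all cases
\[
 \phi_v^{A(T^-)}\le\phi_v^{A(T^+)}+\mathbf 1[v\in A(T^+)].
\]
The event $v\in T$ has probability $1/2$, and is independent of the pair $(T^-,T^+)$. Taking expectations and dividing by $2$, we obtain
\[
 \Ex\bigl[\mathbf 1[v\notin T]\,\phi^A_v\bigr]\le\Ex\bigl[\mathbf 1[v\in T]\,\phi^A_v\bigr]+\Prb[v\in A].
\]
Multiply by $c_v$ and sum over $v$. By \eqref{eq:cheap} and \eqref{eq:inside}, this gives $\Ex\bigl[\sum_{v\notin T}c_v\phi^A_v\bigr]\le3\theta\,c(Z)$.

Finally, $G(T)\le G(A)\le\sum_{v\in Z}c_v\phi^A_v$, and the last sum has expectation at most $5\theta\,c(Z)$.
\end{proof}

\subsection{Ranges missed by a sample}

For $\mu\in\R_{\ge0}^V$, a \emph{Poisson sample of intensity $\mu$} is a set that contains each $v$ independently with probability $1-\exp(-\mu_v)$. The next lemma says that all the ranges missed by such a sample lie, up to bounded mass, in one common fractional set $u$ that is small at every element.

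\begin{lemma}\label{lem:missed}
Let $\delta\in(0,1)$ and $t=4(20/\delta)^4g$. For every $\mu\in\R_{\ge0}^V$, one can assign to each $T\subseteq V$ a vector $u(T)\in[0,1]^V$ so that
\begin{itemize}
\item[(a)] $\sum_{v\in e}\mu_v\bigl(1-u_v(T)\bigr)\le t$ for every range $e$ disjoint from $T$;
\item[(b)] $\Ex[u_v(T)]\le\delta$ for every $v$, when $T$ is a Poisson sample of intensity $\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Elements with $\mu_v=0$ get $u_v=0$ and are ignored. Let $Q(T)$ be the polytope of vectors $u\in[0,1]^V$ that satisfy (a). It contains the all-ones vector. The assignments with $u(T)\in Q(T)$ for all $T$ form a compact convex set. By the minimax theorem, it therefore suffices to prove, for every $c\in\R_{\ge0}^V$, that
\begin{equation}\label{eq:goal}
 \Ex[D(T)]\le\delta\sum_vc_v\mu_v,
 \qquad\text{where}\qquad D(T)=\min_{u\in Q(T)}\sum_vc_v\mu_vu_v.
\end{equation}
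By continuity, we may assume that $c>0$.

Put $\theta=\delta/20$, so that $t=2b$. We dualize the constraints (a), and then use $\min\{a,1\}\le2\psi(a)$:
\begin{align*}
 D(T)&=\max_{y\text{ avoids }T}\ \min_{u\in[0,1]^V}\Bigl(\sum_v\mu_v\bigl(c_vu_v+\ell_y(v)(1-u_v)\bigr)-t|y|\Bigr)\\
 &=\max_{y\text{ avoids }T}\Bigl(\sum_v\mu_v\min\{\ell_y(v),c_v\}-t|y|\Bigr)\\
 &\le2\max_{y\text{ avoids }T}\Bigl(\sum_v\mu_vc_v\,\psi\bigl(\ell_y(v)/c_v\bigr)-b|y|\Bigr).
\end{align*}

Let $T_1$ and $T_2$ be independent multisets, each with an independent Poisson$(\mu_v)$ number of copies of every $v$. Let $Z$ be their disjoint union. We may take $T$ to be the support of $T_1$. Condition on $T_1$, and fix a maximizer $y$ of the last expression above. Its sum is the conditional expectation of $\sum_{v\in T_2}c_v\psi(\ell_y(v)/c_v)$, and extending this sum from $T_2$ to $Z$ cannot decrease it. Hence $D(T)\le2\Ex[G_Z(T_1)\mid T_1]$.

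Conditioned on $Z$, the multiset $T_1$ is distributed as a uniformly random subset of $Z$. So Lemma~\ref{lem:half} gives
\[
 \Ex[D(T)]\le10\theta\Ex[c(Z)]=20\theta\sum_vc_v\mu_v,
\]
which is \eqref{eq:goal}.
\end{proof}

\subsection{Residual demands}

Fix $\delta=1/512$, let $t$ be as in Lemma~\ref{lem:missed}, and put $\rho=32t=O(g)$. As in \cite{CCH12}, a \emph{$\rho x$-sample} contains each $v$ independently with probability $\min\{1,\rho x_v\}$.

\begin{lemma}\label{lem:contract}
If $x$ is feasible for the LP of $\I$, and $R$ is a $\rho x$-sample, then $\Ex[f(\I\setminus R)]\le(c\cdot x)/4$.
\end{lemma}

\begin{proof}
The elements with $x_v>1/4$ always belong to $R$. Passing to the residual instance, we may assume that $x_v\le1/4$ for all $v$. Since $f(\I\setminus R)$ is non-increasing in $R$, we may also replace $R$ by a Poisson sample of intensity $\rho x$. We generate it as $R=\{v:\xi_v\le1\}$, where the $\xi_v$ are independent exponential variables of rates $\rho x_v$.

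Let $k\in\{2,4,8,\dots\}$. Split $R$ into the disjoint parts
\[
 T_j=\{v:(j-1)/k<\xi_v\le j/k\},\qquad j=1,\dots,k.
\]
Conditioned on $T_1,\dots,T_{j-1}$, the part $T_j$ is a Poisson sample. Its intensity $\mu^j$ is $0$ on the earlier parts, and $\rho x/k$ elsewhere. Let $u^j=u(T_j)$ be the vector that Lemma~\ref{lem:missed} provides for $\mu^j$. Put
\[
 U_k=\Bigl\{v:\frac1k\sum_{j=1}^ku^j_v\ge\frac14\Bigr\}
 \qquad\text{and}\qquad U=U_2\cup U_4\cup U_8\cup\cdots.
\]

We first show that $U$ is small. Fix $v$ and $k$. By (b), each conditional mean $\Ex[u^j_v\mid T_1,\dots,T_{j-1}]$ is at most $\delta$. The differences between the $u^j_v$ and these conditional means are uncorrelated, and each has variance at most $\Ex[(u^j_v)^2]\le\delta$. If $v\in U_k$, then the average of these differences is at least $1/4-\delta\ge1/8$. By Chebyshev's inequality, $\Prb[v\in U_k]\le64\delta/k$. Summing over $k$ gives
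\[
 \Prb[v\in U]\le64\delta=1/8.
\]

Now consider a range $e$ with $|R\cap e|<d$, where $d=d(e)$. Take the power of two $k$ with $2d\le k<4d$. The parts are disjoint, so the set $J$ of indices $j$ with $T_j\cap e=\emptyset$ has size at least $k/2$. For each $j\in J$, property (a) gives
\[
 \sum_{v\in e\setminus R}x_v(1-u^j_v)\le\frac{tk}{\rho}\le\frac d8.
\]
If $v\notin U$, then the average of $u^j_v$ over $j\in J$ is less than $1/2$. Averaging the last inequality over $J$ thus yields $x(e\setminus(R\cup U))\le d/4$. We also have $x(e\cap R)\le d/4$, because $|e\cap R|<d$ and $x\le1/4$. Since $x(e)\ge d$, we conclude that
\[
 x\bigl(e\cap(U\setminus R)\bigr)\ge d/2.
\]
So the vector that equals $2x$ on $U\setminus R$, and $0$ elsewhere, is feasible for $\I\setminus R$. Its expected cost is at most $2\cdot\frac18\,(c\cdot x)$.
\end{proof}

\subsection{The algorithm}

While some demand is unmet, solve the LP of the current residual instance, take a $\rho x$-sample from its solution $x$, and add the sample to the output. This is iterative randomized rounding in the sense of Byrka et al.\ \cite{BGRS13}. Govindarajan and Sreesankar \cite{GS26} recently used such a loop for piercing rectangles.

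\begin{theorem}\label{thm:weighted}
Let $\I$ be a weighted multi-cover instance on a set system with weighted hereditary gap $\gw$. One can compute, in expected polynomial time, a multi-cover of expected cost $O(\gw f(\I))$.
\end{theorem}

\begin{proof}
Let $f_j$ be the LP value at the start of round $j=0,1,\dots$, with $f_j=0$ after termination. Suppose that $g\ge\gw$. Then $g$ also bounds the weighted hereditary gap of every residual instance, and Lemma~\ref{lem:contract} gives $\Ex[f_j]\le f(\I)/4^j$. The expected cost of round $j$ is at most $\rho\Ex[f_j]$. So the expected total cost is at most $\frac43\rho f(\I)=O(g\,f(\I))$.

For any $g\ge1$, each round has $\rho x(V)\ge1$, and so picks a new element with probability at least $1/2$. The expected number of rounds is therefore at most $2|V|$. We run the algorithm with $g$ equal to each power of two up to $2|V|$, and return the cheapest output. One of these values lies between $\gw$ and $2\gw$.
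\end{proof}

\section{Generalizations and Applications}\label{sec:apps}

\subsection{Classes of set systems}

Any bound on nets, or on the LP gap of set cover, that holds for a class closed under deletions now transfers to multi-cover with arbitrary demands.
\begin{itemize}
\item If $(V,E)$ has VC dimension $D\ge1$, then $\alpha(s)=O(D\log2s)$ \cite{BEHW89}. This recovers the $O(D\log 2f)$ ratio of \cite{CCH12}. Their results for halfspaces, unit cubes and shapes of low union complexity follow in the same way from the nets of \cite{CV07,AES10}.
\item The bound of \cite{CGKS12} on the weighted gap in terms of shallow-cell complexity gives the weighted multi-cover ratios of \cite{BP16}.
\item For points and axis-parallel boxes in $\R^2$ or $\R^3$, we have $\alpha(s)=O(\log\log(s+4))$ \cite{AES10}. So choosing the fewest input points such that each box receives its demand has an $O(\log\log(f+4))$ approximation.
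\item If the incidence matrix is balanced, then $\gw=1$ \cite{FHO74}. So weighted covering with a balanced matrix and an arbitrary integer right-hand side has an $O(1)$ approximation.
\item Let $h\ge2$. Suppose that every $W\subseteq V$ has a $2$-coloring in which no set $e\cap W$ of size at least $h$ is monochromatic. Then $\gw\le5000h$ \cite{Pal26}, so weighted multi-cover has an $O(h)$ approximation.
\end{itemize}

\subsection{Large demands and relative approximations}

When repetition is allowed, the LP has the constraint $x\ge0$ in place of $x\in[0,1]^V$.

\begin{corollary}\label{cor:large}
Consider an unweighted instance with repetition, with LP value $f$, in which every positive demand is at least $d\ge1$. Let $\alpha=\alpha(12f)$. One can compute in randomized polynomial time a multi-cover of size
\[
 \Bigl(1+O\bigl(\sqrt{\alpha/d}+\alpha/d\bigr)\Bigr)f.
\]
\end{corollary}

\begin{proof}
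Let $x$ be optimal, and put $\lambda=\sqrt{\alpha d}\ge1$ and $\hat x=(1+\lambda/d)x$. Take $\lfloor\hat x_v\rfloor$ copies of each $v$, and round the fractional parts by Theorem~\ref{thm:round}. This is valid because $6\hat x(V)/\lambda\le12f$. A range of positive demand receives at least $\hat x(e)-\lambda\ge d(e)$ elements. The total size is at most $(1+\lambda/d)(1+C\alpha/\lambda)f$.
\end{proof}

For multi-cover with repetition, \cite{CCH12} used the lower half of the relative approximation bound of Li, Long and Srinivasan \cite{LLS01}. That half follows from the existence of nets alone. In particular, it needs no logarithmic factor when the nets have linear size.

\begin{corollary}\label{cor:rel}
Let $\eps,p\in(0,1)$, and let $\alpha=\alpha\bigl(6(C+1)/(\eps p)\bigr)$. Every non-empty $W\subseteq V$ has a subset $X$ of size $O(\alpha/(\eps^2p))$ such that
\[
 \frac{|X\cap e|}{|X|}\ge(1-\eps)\frac{|W\cap e|}{|W|}\qquad\text{for every range $e$ with }|W\cap e|\ge p|W|.
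\]
\end{corollary}

\begin{proof}
Put $\eps'=\eps/(C+1)$ and $s=\alpha/(\eps'^2p)$. If $s\ge|W|$, take $X=W$. Otherwise apply Theorem~\ref{thm:round} with $x=s/|W|$ on $W$ and $\lambda=\eps'ps=\alpha/\eps'$. Then $|X|\le(1+C\eps')s$, and each range in question has $|X\cap e|\ge(1-\eps')s|W\cap e|/|W|$. Finally, $(1-\eps')/(1+C\eps')\ge1-\eps$.
\end{proof}

\subsection{Arbitrary coefficients}

Let $A$ be a non-negative matrix with columns indexed by $V$. Its \emph{level system} has the ranges $e_{i,a}=\{v:A_{iv}\ge a\}$, for all rows $i$ and all $a>0$.

\begin{theorem}\label{thm:cip}
If the level system of $A$ has weighted hereditary gap $\gw$, then the program
\[
 \min\{c\cdot X: AX\ge b,\ X\in\{0,1\}^V\},\qquad c\ge0,
\]
has a randomized $O(\gw)$ approximation.
\end{theorem}

\begin{proof}
For $S\subseteq V$, let $b^S_i=\max\{0,b_i-\sum_{v\in S}A_{iv}\}$. Every integer solution satisfies the knapsack-cover inequalities
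\[
 \sum_{v\notin S}\min\{A_{iv},b_i^S\}\,x_v\ge b^S_i .
\]
The ellipsoid method finds in polynomial time a vector $x\in[0,1]^V$, of cost at most the integer optimum, that satisfies these inequalities for the particular set $S=\{v:x_v\ge1/2\}$ \cite{CFLP00,KY05}.

Let $x'$ equal $2x$ outside $S$, and $0$ on $S$. Give each range $e$ of the level system the demand $\lfloor x'(e)\rfloor$. Theorem~\ref{thm:weighted}, applied on $V\setminus S$, yields a multi-cover $X\subseteq V\setminus S$ of expected cost $O(\gw\,c\cdot x)$. For each row $i$,
\[
 \sum_{v\in X}\min\{A_{iv},b^S_i\}=\int_0^{b^S_i}|X\cap e_{i,a}|\,da
 \ge\int_0^{b^S_i}\bigl(x'(e_{i,a})-1\bigr)\,da\ge2b^S_i-b^S_i=b_i^S.
\]
So $S\cup X$ is feasible. Since $c(S)\le2\,c\cdot x$, the theorem follows.
\end{proof}

For example, let $V$ be a set of transmitters in the plane with arbitrary costs. Suppose that each receiver needs a given total signal, and that the signal is any non-increasing function of distance. The level sets are then cut out by disks, so $\gw=O(1)$ \cite{CGKS12}, and we obtain a constant factor approximation.

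\section{Conclusions}

Up to an absolute constant, demands do not change the hereditary integrality gap of a set system, and this gap can always be attained in randomized polynomial time. Future improvements for nets, or for LP-based set cover, will therefore apply to multi-cover with no further work. We made no attempt to optimize the constants, which are large.

Two questions remain. First, we proved the trade-off $1+O(\alpha/\lambda)$ only without costs. Does it hold with costs, with $\gw$ in place of $\alpha$? This seems to call for a weighted substitute for Lemma~\ref{lem:dev}. Second, can the algorithms be made deterministic for an arbitrary set system? The obvious obstacle is that $E^m$ may have exponential size.

\end{document}
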